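\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{Thm}[subsection]{Theorem}
\newtheorem{Lem}[subsection]{Lemma}
\newtheorem{Prop}[subsection]{Proposition}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}\newcommand{\ZZ}{\mathbb Z}\newcommand{\RR}{\mathbb R}
\newcommand{\NN}{\mathbb N}\newcommand{\PP}{\mathbb P}\newcommand{\BA}{\mathbb A}
\newcommand{\VV}{\mathbb V}\newcommand{\WW}{\mathbb W}
\newcommand{\CK}{\mathcal K}\newcommand{\CO}{\mathcal O}\newcommand{\CL}{\mathcal L}
\newcommand{\CM}{\mathcal M}
\newcommand{\Gr}{\operatorname{Gr}}\newcommand{\oGr}{\overline{\Gr}{}}
\newcommand{\bGr}{\mathbf{Gr}}\newcommand{\obGr}{\overline{\mathbf{Gr}}{}}
\newcommand{\bS}{\mathbf S}\newcommand{\bT}{\mathbf T}
\newcommand{\fS}{\mathfrak S}\newcommand{\fT}{\mathfrak T}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}\newcommand{\fg}{\mathfrak g}
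\newcommand{\fh}{\mathfrak h}\newcommand{\fn}{\mathfrak n}
\newcommand{\hL}{\widehat\Lambda}\newcommand{\hT}{\widehat T}
\newcommand{\aff}{{\operatorname{aff}}}\newcommand{\ev}{\operatorname{ev}}
\newcommand{\ch}{\operatorname{ch}}\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}\newcommand{\eps}{\varepsilon}

\begin{document}
\title[The double affine Grassmannian at level zero]{The double affine Grassmannian at level zero: Satake correspondence via rational curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The geometric Satake correspondence for an affine Kac-Moody group has been pursued for coweights in the Tits cone. We treat the coweights of level zero, for every untwisted affine group. We construct the corresponding Schubert varieties and prove that their Mirkovi\'c-Vilonen cycles form bases of the extremal weight modules and global Weyl modules of the Langlands dual affine Lie algebra, compatibly with fusion. It follows that $q$-Whittaker polynomials count the families of rational curves of maximal dimension on the usual affine Schubert varieties. They also count the divisors computing the minimal log discrepancies of these varieties.
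\end{abstract}
\maketitle

\section{Introduction}

\subsection{The usual affine Grassmannian}
Let $G$ be an almost simple simply connected complex group, with maximal torus $T$, Weyl group $W$, opposite maximal unipotent subgroups $N,N_-$, and dual Coxeter number $h^\vee$. Put $\CK=\CC((s))$ and $\CO=\CC[[s]]$. We write $\Gr$ for the affine Grassmannian of the adjoint group, $\Lambda$ for the coweight lattice of that group, and $\Lambda^+$ for the dominant coweights. The orbits of $G(\CO)$, $N(\CK)$, $N_-(\CK)$ through $s^\mu\in\Gr$ are denoted by $\Gr^\mu$, $\fS_\mu$, $\fT_\mu$. Put $|\mu|=\la\mu,\rho^\vee\ra$, where $\rho^\vee$ is the half sum of the positive roots.

Let $L(\lambda)$ be the simple module of highest weight $\lambda\in\Lambda^+$ over the dual Lie algebra $\fg^\vee$. Mirkovi\'c and Vilonen \cite{MV} proved that $\Gr^\lambda\cap\fT_\mu$ has pure dimension $|\lambda-\mu|$ and that
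\begin{equation}\label{mv}
H_c^{2|\lambda-\mu|}(\Gr^\lambda\cap\fT_\mu)\simeq L(\lambda)_\mu .
\end{equation}
The Chevalley generators act by intersection with a hyperplane \cite{Gi,Va,BKK}.

\subsection{The group $G_\aff$}
Braverman and Finkelberg \cite{BF1,BF3} proposed to extend this picture to the affine Kac-Moody group $G_\aff$, working with finite-dimensional pieces of its affine Grassmannian. In \cite{BF3} the analogs of $\Gr^\lambda\cap\fT_\mu$ appear as central fibers of the convolution with affine Zastava. Later, Nakajima \cite{N2} constructed the representations in type $A$, and Bouthier and Vasserot \cite{BV} obtained an equivalence of abelian categories.

These works concern dominant coweights of $G_\aff$ and highest weight modules. A noncentral coweight of level zero is conjugate neither to a dominant nor to an antidominant one, so it is out of their range. Yet these are the coweights of the loop group of $G$ itself. On the dual side, level zero is where the adjoint representation and the loop modules live. The goal of this paper is to prove the analog of \eqref{mv} at level zero.

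\subsection{Level zero modules}\label{modules}
Let $\fa=\fg^\vee_\aff$ be the Langlands dual affine Lie algebra. It is twisted if $G$ is not simply laced. Let $\fh$ be its Cartan subalgebra and $e_i,f_i,h_i$ its Chevalley generators, $i\in I_\aff=I\sqcup\{0\}$. Let $\fn$ be the subalgebra generated by the $f_i$, and put $\fb=\fh\oplus\fn$ and $U=U(\fn)$.

We view $\hL=\Lambda\oplus\ZZ\delta$ as a lattice of level zero weights of $\fa$. The simple roots of $\fa$ are the simple coroots $\alpha_i$ of $G$ and $\alpha_0=\delta-\theta$, where $\theta$ is the coroot of the highest root $\theta^\vee$. We extend $|\cdot|$ linearly by $|\delta|=h^\vee$, so that $|\alpha_i|=1$ for all $i\in I_\aff$. We normalize the invariant form on $\Lambda$ by $(\theta,\theta)=2$, and put $r_i=(\alpha_i,\alpha_i)/2$ for $i\in I$, and $r_0=1$.

For $\lambda\in\Lambda^+$ let
$$K_\lambda=\operatorname{conv}(W\lambda)+\RR\delta\subset\hL_\RR .$$
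Let $V(\lambda)$ be the largest $\fa$-module generated by a vector $v$ of weight $\lambda$ and having all its weights in $K_\lambda$. It is integrable. This is the classical form \cite{CP} of Kashiwara's {\em extremal weight module} \cite{Kas}. There are unique vectors $v_w$, $w\in W_\aff$, with $v_e=v$ and $v_{s_iw}=f_i^nv_w/n!$ whenever $n=\la w\lambda,h_i\ra\geq0$. (These conditions are consistent by the Verma identities in rank two.) The subspaces $V_w(\lambda)=Uv_w$ are the {\em Demazure submodules}.

In particular, $\WW(\lambda)=V_e(\lambda)$ is stable under the current algebra $\fg^\vee+\fb$, and it is the {\em global Weyl module} (see \ref{endproof}). We denote by $\WW(\lambda)_d$ the sum of its weight spaces of weights in $\Lambda-d\delta$. With $q=e^{-\delta}$, Chari and Ion \cite{CI} proved that
\begin{equation}\label{char}
\ch\WW(\lambda)=\frac{P_\lambda(q)}{(q)_\lambda},\qquad
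(q)_\lambda=\prod_{i\in I}\prod_{k=1}^{\la\lambda,h_i\ra}(1-q^{r_ik}).
\end{equation}
Here $P_\lambda(q)$ is the character of the local Weyl module. It equals the Macdonald polynomial attached to $\fa$ at $t=0$, also called the $q$-Whittaker polynomial.

\subsection{The level zero Grassmannian}
The ample generator $\CL$ embeds each component of $\Gr$ into the projectivization of a level one module over the central extension of $G(\CK)$. Let $\VV$ be the sum of these modules, and choose $y_\mu\in\VV$ with $s^\mu=[y_\mu]$. We define
$$\obGr^\lambda=\{[p]\in\PP(\VV[t^{\pm1}]):\ [p(c)]\in\oGr^\lambda\text{ for almost all }c\in\CC^*\},\qquad
\bGr=\bigcup_\lambda\obGr^\lambda .$$
These are increasing unions of projective varieties. A point $x=[p]$ defines a map $\phi_x:\PP^1\to\Gr$. The points for which $p$ has no zeros on $\CC^*$ form a $\ZZ$-torsor over $\Gr(\CC[t^{\pm1}])$, and this $\ZZ$ accounts for the center of $G_\aff$. The zeros of $p$ play the role of Uhlenbeck defects.

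Let $p=p_mt^m+\dots+p_nt^n$ with $p_m,p_n\neq0$. We put $[p]\in\bS_{\nu+n\delta}$ if $[p_n]\in\fS_\nu$, and $[p]\in\bT_{\mu+m\delta}$ if $[p_m]\in\fT_\mu$. We write $s^{\mu+m\delta}=[t^my_\mu]$. We fix a $T$-homogeneous linear form $\tau_\mu$ on $\VV$ with $\tau_\mu(y_\mu)=1$, and put $\tau_{\mu+k\delta}(p)=\tau_\mu(p_k)$.

We shall see that, for $\nu,\mu\in\hL$, the intersection $\bS_\nu\cap\bT_\mu$ is a variety of dimension at most $|\nu-\mu|$. The closure of an irreducible component of dimension $|\nu-\mu|$ is called an {\em MV cycle of type $(\nu,\mu)$}. Our main result is the following.

\begin{Thm}\label{main}
Let $\lambda\in\Lambda^+$, $w\in W_\aff$, $\nu=w\lambda$ and $\mu\in\hL$.

{\rm(a)} There is a canonical isomorphism
$$H_c^{2|\nu-\mu|}(\obGr^\lambda\cap\bS_\nu\cap\bT_\mu)\simeq V_w(\lambda)_\mu .$$
Thus the MV cycles $Z\subset\obGr^\lambda$ of type $(\nu,\mu)$ give a basis $\{b_Zv_w\}$ of $V_w(\lambda)_\mu$.

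{\rm(b)} If $Z'\subset\obGr^\lambda$ has type $(\nu,\mu+\alpha_i)$, then the coefficient of $b_Zv_w$ in $r_if_ib_{Z'}v_w$ is the multiplicity of $Z'$ in the hyperplane section $\dv(\tau_\mu|_Z)$.

{\rm(c)} The union of these bases over all $w\in W_\aff$ is a basis of $V(\lambda)$.

{\rm(d)} The homomorphism $V_w(\lambda_1+\lambda_2)\to V_w(\lambda_1)\otimes V_w(\lambda_2)$, $v_w\mapsto v_w\otimes v_w$, is the transpose of the fusion of MV cycles in the Beilinson-Drinfeld Grassmannian. In particular its matrix entries are nonnegative integers.
\end{Thm}

\subsection{Rational curves}
Theorem \ref{main} has consequences for the usual Schubert varieties. Let $\CM^\lambda_d$ be the variety of maps $\PP^1\to\oGr^\lambda$ of $\CL$-degree $d$ whose image meets $\Gr^\lambda$. Let $\ev:\CM_d^\lambda\to\oGr^\lambda$ be the evaluation at $0$.

\begin{Thm}\label{curves}
{\rm(a)} For $\mu\in\Lambda$ we have $\dim\ev^{-1}(\fT_\mu)\leq|\lambda-\mu|+h^\vee d$. The components of this dimension form a basis of $\WW(\lambda)_{\mu-d\delta}$.

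{\rm(b)} For $\mu\in\Lambda^+$, the number of components of $\ev^{-1}(s^\mu)$ of dimension $|\lambda-\mu|+h^\vee d$ is the multiplicity of $L(\mu)$ in $\WW(\lambda)_d$. The complex $\ev_!\CC[2|\lambda|+2h^\vee d]$ lies in perverse degrees $\leq0$, and its ${}^pH^0$ is the Satake sheaf of $\WW(\lambda)_d$.

{\rm(c)} The number of components of $\CM_d^\lambda$ of the maximal possible dimension $\dim\Gr^\lambda+h^\vee d$ is the coefficient of $q^d$ in $1/(q)_\lambda$.
\end{Thm}

Smaller components do occur. For $G=\operatorname{Sp}(4)$ the variety $\oGr^\theta$ is a cone, so $\CM^\theta_1$ is nonempty, whereas $(q)_\theta=1-q^2$.

\subsection{Discrepancies}
The variety $\oGr^\lambda$ is normal and its canonical divisor is Cartier. For a prime divisor $E$ on a smooth model $Y\to\oGr^\lambda$, let $a(E)=1+\ord_EK_{Y/\oGr^\lambda}$ be its log discrepancy. Let $o(E)$ be the order along $E$ of the section $\tau_\lambda$ of $\CL$.

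\begin{Thm}\label{mld}
Let $\mu<\lambda$ be dominant. The minimum of $a(E)$ over the divisors $E$ with center $\oGr^\mu$ is $|\lambda-\mu|$, that is, half the codimension of $\Gr^\mu$. The set $\mathcal D^\lambda_\mu$ of divisors attaining it is finite, and
$$P_\lambda(q)=\ch L(\lambda)+\sum_{\mu<\lambda}\ \sum_{E\in\mathcal D^\lambda_\mu}q^{o(E)}\ch L(\mu).$$
\end{Thm}

For $G=\operatorname{SL}(n)$ this says that $\sum_{E\in\mathcal D^\lambda_\mu}q^{o(E)}$ is the Kostka-Foulkes polynomial $K_{\mu'\lambda'}(q)$ of the transposed partitions.

\subsection{Relation to other work}
The definition of $\bGr$ imitates the model of semi-infinite flags by Drinfeld's quasimaps \cite{FM}. The locus in $\bS_\nu\cap\bT_\mu$ where $p$ has no zeros is a central fiber of the open affine Zastava. So, before imposing the condition $Z\subset\obGr^\lambda$, our cycles are the double MV cycles of \cite{BFG,Mu}, and their number is known from \cite{BFG}. We do not use this identification, and we recover the number on the way.

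Several tools come from the finite-dimensional theory. These are the dimension estimate by hyperplane sections \cite{MV}, the reduction to rank one \cite{BG,BFG}, moment polytopes \cite{An,Kam}, and equivariant multiplicities \cite{BKK}. Lemma \ref{reflection} is a geometric form of Saito's reflection \cite{Sa}. The closest relative of Theorem \ref{convex} is Baumann's description of MV polytopes in finite type through the coproduct \cite{Ba}.

Level zero modules have other geometric realizations, in the $K$-theory of quiver varieties \cite{N1} and in the coherent cohomology of quasimap spaces \cite{BF4}. These do not involve Schubert varieties of the dual group. For minuscule $\lambda$, Theorem \ref{main}(b) is parallel to the description of the quantum Chevalley formula by the dual loop algebra \cite{LT}. Perrin \cite{P1,P2} found the components of the spaces of rational curves on minuscule Schubert varieties and on homogeneous cones; the latter include $\oGr^\theta$.

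We do not construct a category of perverse sheaves on $\bGr$. What we prove is the correspondence in its Mirkovi\'c-Vilonen form \eqref{mv}, together with the Lie algebra action and fusion.

\subsection{Structure of the paper}
In Section \ref{polytopes} we study a torus action on $\bGr$. In Section \ref{enveloping} we identify the span of all MV cycles with the dual of $U$, and we find the span of the cycles whose polytope lies in a given convex set. Theorem \ref{main} is proved in Section \ref{extremal}. Theorems \ref{curves} and \ref{mld} are proved in Section \ref{rational}.

\section{Moment polytopes}\label{polytopes}

\subsection{The torus}
The torus $\hT=T\times\CC^*$ acts on $\VV[t^{\pm1}]$ by $(a,c)p(t)=a\,p(c^{-1}t)$. The group $T$ acts on $y_\mu$ by the character $-(\mu,\cdot)$. We may therefore identify the real character space of $\hT$ with $\hL_\RR$ in such a way that $t^ny_\mu$ has weight $\mu+n\delta$. All weights of $\hT$ are understood in this sense.

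For $x=[p]\in\bGr$, let $P(x)$ be the convex hull of the weights of the nonzero components of $p$. If $F$ is a face of $P(x)$, the sum of the components with weights in $F$ defines a point of the closure of $\hT x$. For an irreducible subvariety $Z$, let $P(Z)$ be the polytope of its general point. It contains $P(x)$ for all $x\in Z$. Put $C=\sum_{i\in I_\aff}\RR_{\geq0}\alpha_i$.

\begin{Lem}\label{edges}
{\rm(a)} The $\hT$-fixed points of $\bGr$ are the $s^\mu$, $\mu\in\hL$. Every edge of $P(x)$ is parallel to a root of $\fa$.

{\rm(b)} We have $x\in\bS_\nu$ if and only if $\nu\in P(x)\subset\nu-C$. We have $x\in\bT_\mu$ if and only if $\mu\in P(x)\subset\mu+C$.

{\rm(c)} Suppose that $\phi_x$ maps to the component of $s^\lambda$. Then $x\in\obGr^\lambda$ if and only if $P(x)\subset K_\lambda$.
\end{Lem}

\begin{proof}
(a) Let $a\in T$ be an element on which no root is trivial. Its fixed points in $\Gr$ are the $s^\mu$, since each Iwahori orbit is a product of root subgroups. This gives the first claim.

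For the second we may assume that $P(x)$ is a segment. Suppose that it is parallel to no root. The real roots of $\fa$ are proportional to those of $G_\aff$, viewed as characters of $\hT$. Hence the direction of the segment is annihilated by a rational cocharacter $(\eta,1)$ such that no root of $G$ is integral on $\eta$. The element $(\exp2\pi\sqrt{-1}\eta,1)$ then fixes $x$, so $\phi_x$ is constant and equal to some $s^\mu$. Thus $p\in\CC[t^{\pm1}]y_\mu$ and the segment is parallel to $\delta$, a contradiction.

(b) By (a), every edge has its direction in $C$ or in $-C$. So $|\cdot|$ attains its maximum on $P(x)$ at a single vertex $\nu$, and $P(x)\subset\nu-C$. The coefficient of $\delta$ is nonnegative on $C$, so $\nu$ is a weight of the top term $p_nt^n$. If $[p_n]\in\fS_\kappa$, then $p_n$ is a nonzero multiple of $y_\kappa$ plus terms of lower weight. Hence $\nu=\kappa+n\delta$. The case of $\bT_\mu$ is the same.

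(c) For general $c$, the $T$-polytope of $\phi_x(c)$ is the projection of $P(x)$ to $\Lambda_\RR$. The polytope of a point of $\Gr^\kappa$, $\kappa\in\Lambda^+$, lies in $\operatorname{conv}(W\kappa)$. It contains an element of $W\kappa$, because the $W$-translates of $\fS_\kappa\cap\Gr^\kappa$ cover $\Gr^\kappa$. The claim follows.
\end{proof}

\begin{Prop}\label{dimension}
{\rm(a)} $\bS_\nu\cap\bT_\mu$ is a variety of dimension at most $|\nu-\mu|$. It is empty unless $\nu-\mu\in\sum\NN\alpha_i$.

{\rm(b)} Let $Z$ be an MV cycle of type $(\nu,\mu)$. Every component of $\dv(\tau_\mu|_Z)$ is an MV cycle of type $(\nu,\mu+\alpha_i)$ for some $i$. Every component of $\dv(\tau_\nu|_Z)$ is an MV cycle of type $(\nu-\alpha_i,\mu)$ for some $i$.

{\rm(c)} For a general point $[p]$ of $Z$, the polynomial $p$ has no zeros on $\CC^*$.
\end{Prop}

\begin{proof}
If the intersection is nonempty, then $\nu-\mu$ lies in $C$. It also lies in the root lattice, since $\phi_x$ maps to a single component of $\Gr$. Consider all $x$ over this component with $P(x)\subset(\nu-C)\cap(\mu+C)$. This region is bounded, so these points form a projective variety by Lemma \ref{edges}(c). If $\mu\in P(x)$ for such a point, then $\mu$ is a vertex, the corresponding component of $p$ represents $s^\mu$, and $\tau_\mu(p)\ne0$. The same holds for $\nu$. Thus $\bS_\nu\cap\bT_\mu$ is the open subset $\tau_\nu\tau_\mu\neq0$.

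Let $Z$ be the closure of a component of positive dimension. Its section by $\tau_\mu=0$ has pure dimension $\dim Z-1$. It is covered by finitely many sets $\bS_{\nu'}\cap\bT_{\mu'}$ with $\nu'\leq\nu$ and $\mu'>\mu$. Induction on $|\nu-\mu|$ gives (a), and then (b) follows by comparing dimensions.

The points of $\bS_\nu\cap\bT_\mu$ with a zero are in the image of $\CC^*\times(\bS_\nu\cap\bT_{\mu+\delta})$ under $(c,p)\mapsto(1-ct^{-1})p$. This image has dimension at most $|\nu-\mu|+1-h^\vee$, which gives (c).
\end{proof}

\subsection{The operators $E_i^\pm$}\label{operators}
Translation by $s^\kappa$, $\kappa\in\Lambda$, preserves $\CL$, so it comes from a linear automorphism of $\VV$. Together with multiplication by $t$, this gives an action of $\hL$ on $\bGr$ which translates polytopes. Let $A_\alpha$ be the vector space whose basis is the set of MV cycles of type $(\nu,\nu-\alpha)$, taken up to translation. We call $\alpha$ the degree of such a cycle. We have $A_0=\CC$. On $A=\bigoplus A_\alpha$ we define operators $E_i^\pm:A_\alpha\to A_{\alpha-\alpha_i}$ by
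$$\dv(\tau_\nu|_Z)=\sum_ir_iE_i^+Z,\qquad\dv(\tau_\mu|_Z)=\sum_ir_iE_i^-Z,$$
where $Z$ has type $(\nu,\mu)$.

The automorphism $p(t)\mapsto\dot w_0p(t^{-1})$ acts on polytopes by $\omega(\mu+n\delta)=w_0\mu-n\delta$, and $-\omega$ permutes the simple roots. It exchanges the sets $\bS$ and $\bT$. So every statement below has a mirror version in which the signs $\pm$ are exchanged.

\subsection{Rank one}\label{rankone}
For $i\in I$ and $a\in\CK$, let $u_i^\pm(a)\in G(\CK)$ be the elements of the root subgroups for the $i$-th simple root and its negative. Let $u_0^\pm(a)$ be the element of the root subgroup for $\mp\theta^\vee$ with parameter $at^{\mp1}$. All these elements act on $\VV[t^{\pm1}]$ and preserve $\bGr$. For $a\in\CO$ they preserve each $\obGr^\lambda$. The operator $u_i^\pm(a)$ is the exponential of a locally nilpotent operator of weight $\mp\alpha_i/r_i$. Consequently $u_i^-(\CK)$ preserves each $\bT_\mu$, and for a linear form $\xi$ on $\hL_\RR$ we have
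\begin{equation}\label{max}
\max_{P(u_i^-(a)x)}\xi=\max_{P(x)}\xi\qquad\text{if }\xi(\alpha_i)\leq0 .
\end{equation}
The usual lift $\dot s_i\in G(\CC[t^{\pm1}])$ satisfies $P(\dot s_ix)=s_iP(x)$.

The points whose polytope lies in a line parallel to $\alpha_i$ form a disjoint union of translates of the affine Grassmannian of $\operatorname{SL}(2)$. For $i\in I$ this is the standard description of the fixed points in $\Gr$ of the connected center of a Levi subgroup. For $i=0$, choose $\eta\in\Lambda$ with $\la\eta,\theta^\vee\ra=-1$. Multiplication by $t^\eta$, corrected on each summand of $\VV$ by a fractional power of $t$, is an automorphism of $\bGr$. It normalizes the action of $\hT$ and conjugates $u_0^\pm$ to root subgroups of $G(\CK)$. This reduces the case $i=0$ to the previous one.

In particular, let $\kappa\in\hL$ and $k=\la\kappa,h_i\ra$. The stabilizer of $s^\kappa$ in $u_i^-(\CK)$ is $u_i^-(s^{-k}\CO)$. For $m>0$, the points with polytope $[\kappa,\kappa+m\alpha_i]$ are exactly
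\begin{equation}\label{coords}
u_i^-\big(s^{-k}(a_1s^{-1}+\dots+a_ms^{-m})\big)s^\kappa,\qquad a_m\neq0 .
\end{equation}

For $x\in\bS_\nu\cap\bT_\mu$, the lines $\nu+\RR\alpha_i$ and $\mu+\RR\alpha_i$ cut out faces
$$[\nu,\nu-\eps_i^+(x)\alpha_i]\qquad\text{and}\qquad[\mu,\mu+\eps_i^-(x)\alpha_i]$$
of $P(x)$. Let $\pi_i^+(x)$ and $\pi_i^-(x)$ be the points attached to these faces. The maps $\pi_i^\pm$ commute with $u_i^+$, $u_i^-$ and $\dot s_i$, since these operators move weights only in the direction of $\alpha_i$. We write $\eps_i^\pm(Z)$ for the value at a general point of $Z$.

\begin{Lem}\label{strings}
Let $Z$ be an MV cycle of type $(\kappa,\mu)$ with $\eps_i^+(Z)=0$, and let $k=\la\kappa,h_i\ra$. For $m\geq0$ let $Z[m]$ be the closure of $u_i^-(s^{-k-m}\CO)Z$.

{\rm(a)} $Z[0]=Z$, and $Z\mapsto Z[m]$ is a bijection onto the set of MV cycles of type $(\kappa+m\alpha_i,\mu)$ with $\eps_i^+=m$.

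{\rm(b)} $E_i^+Z=0$. For $m>0$, the cycle $E_i^+Z[m]-mZ[m-1]$ is a combination of MV cycles with $\eps_i^+<m-1$.
\end{Lem}

\begin{proof}
Put $\Phi=\{x\in\bT_\mu:\pi_i^+(x)=s^\kappa\}$. It is closed in $\bS_\kappa\cap\bT_\mu$, and the cycles $Z$ in question are the closures of its components $F$ of dimension $|\kappa-\mu|$. These are stable under the connected group $u_i^-(s^{-k}\CO)$. Acting by the group elements in \eqref{coords} gives an isomorphism
$$\BA^m\times\Phi\simeq\{x\in\bT_\mu:\ \pi_i^+(x)\in u_i^-(s^{-k-m}\CO)s^\kappa\}.$$
Its open part $a_m\neq0$ is the locus $\eps_i^+=m$ in $\bS_{\kappa+m\alpha_i}\cap\bT_\mu$. This proves (a).

We have $E_i^+Z=0$ because $\kappa-\alpha_i\notin P(Z)$. Let $m>0$. Then $\BA^m\times F$ is the open subset $\tau_\kappa\tau_\mu\neq0$ of $Z[m]$. On it, $\tau_{\kappa+m\alpha_i}/\tau_\kappa$ depends only on $\pi_i^+(x)$. It is a homogeneous polynomial of degree $r_im$ in $a_1,\dots,a_m$, and it vanishes exactly when $a_m=0$. So it is proportional to $a_m^{r_im}$, and $Z[m-1]$ has coefficient $m$ in $E_i^+Z[m]$. The form $\tau_\kappa$ vanishes on every other component of $E_i^+Z[m]$. Such a component has $\eps_i^+<m-1$.
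\end{proof}

\begin{Lem}\label{reflection}
There is a bijection $Z\mapsto Z'$ from the MV cycles of type $(\kappa,\mu)$ with $\eps_i^+=0$ to the MV cycles of type $(s_i\kappa,s_i\mu)$ with $\eps_i^-=0$, such that
$$\max_{P(Z)}\xi=\max_{P(Z')}\xi\circ s_i\qquad\text{whenever }\xi(\alpha_i)\leq0 .$$
\end{Lem}

\begin{proof}
Let $X$ be the set of $x$ with $\pi_i^+(x)\in u_i^-(\CK)s^\kappa$ and $\pi_i^-(x)\in u_i^-(\CK)s^\mu$. Let $\Phi\subset X$ be given by $\pi_i^+(x)=s^\kappa$, and $\Psi\subset X$ by $\pi_i^-(x)=s^\mu$. Then $\Phi$ is the locus $\eps_i^+=0$ in $\bS_\kappa\cap\bT_\mu$, and $\dot s_i\Psi$ is the locus $\eps_i^-=0$ in $\bS_{s_i\kappa}\cap\bT_{s_i\mu}$.

Define $X_n\subset X$ by replacing $\CK$ with $s^{-n}\CO$. Since $\Phi$ and $\Psi$ are of finite type, they lie in $X_n$ for large $n$. The action of $u_i^-(s^{-n}\CO)$ then gives
$$\BA^{n-\la\kappa,h_i\ra}\times\Phi\simeq X_n\simeq\BA^{n-\la\mu,h_i\ra}\times\Psi .$$
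So the components of $\Phi$ of dimension $|\kappa-\mu|$ correspond to the components of $\Psi$ of dimension $|\kappa-\mu|-\la\kappa-\mu,h_i\ra=|s_i\kappa-s_i\mu|$. The claim about $\xi$ follows from \eqref{max}.
\end{proof}

\section{MV cycles and the enveloping algebra}\label{enveloping}

\subsection{The pairing}
By Proposition \ref{dimension}(b), the divisors of $\tau_\nu$ and $\tau_\mu$ on an MV cycle meet properly. Their intersection cycle does not depend on the order \cite[Theorem 2.4]{Fu}. Sorting its components by type, we get $E_i^+E_j^-=E_j^-E_i^+$. Moreover $E_i^+=E_i^-$ on $A_{\alpha_i}$, since any two hyperplane sections of a curve have the same degree.

We pair the free algebra on the $f_i$ with $A$ by letting $\la f_{i_1}\cdots f_{i_n},a\ra$ be the component of $E^-_{i_n}\cdots E^-_{i_1}a$ in $A_0=\CC$. The two facts above give
\begin{equation}\label{adjoint}
\la f_iu,a\ra=\la u,E_i^-a\ra,\qquad\la uf_i,a\ra=\la u,E_i^+a\ra .
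\end{equation}
By Lemma \ref{strings}, the kernel of $E_i^+$ is spanned by the cycles with $\eps_i^+=0$. A cycle killed by all the $E_i^+$ has an empty hyperplane section, so it is a point. Hence the common kernel of the $E_i^+$ is $A_0$. By induction on the degree, the pairing has no kernel in $A$.

\begin{Lem}\label{serre}
The pairing factors through $U\times A$.
\end{Lem}

\begin{proof}
The algebra $U$ is defined by the Serre relations \cite[Theorem 9.11]{Kac}. In view of \eqref{adjoint}, it suffices to pair a Serre element with a cycle $Z$ of its own degree $\alpha=n\alpha_i+\alpha_j$, where $i\ne j$ and $n=1-\la\alpha_j,h_i\ra$.

For any MV cycle $Y$ of type $(\nu,\nu-\beta)$, the affine variety $Y\cap\bS_\nu$ has $s^\nu$ as an attractive fixed point. Let $m(Y)$ be its equivariant multiplicity there, that is, the leading term of the character of its coordinate ring. The function $\tau_{\nu-\beta}/\tau_\nu$ has weight $\beta$, so $\beta\,m(Y)=\sum_kr_k\,m(E_k^-Y)$. Iterating, we obtain
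$$m(Z)=r_i^nr_j\sum_{l=0}^n\frac{\la f_i^{n-l}f_jf_i^l,Z\ra}{l!\,\alpha_i^l\ \alpha(\alpha-\alpha_i)\cdots(\alpha-(n-l)\alpha_i)} .$$
Since $s_i\alpha=\alpha_j-\alpha_i$, the vector $\alpha$ is not proportional to a root. By Lemma \ref{edges}(a), the coordinates on $Z\cap\bS_\nu$ whose weights are not proportional to $\alpha$ have $s^\nu$ as their only common zero. By the graded Nakayama lemma, the coordinate ring is finite over the subring they generate. Hence $m(Z)$ has no pole along $\alpha=0$. The vanishing of the residue reads
$$\sum_l\frac{(-1)^{n-l}}{l!\,(n-l)!}\la f_i^{n-l}f_jf_i^l,Z\ra=0,$$
which is the Serre relation.
\end{proof}

\subsection{A functional equation}
For a linear form $\xi$ on $\hL_\RR$ and a cycle $Z$ of type $(\nu,\mu)$, put $c_\xi(Z)=\max_{P(Z)}\xi-\xi(\nu)$. Consider the series
$$F_\xi=\sum_Ze^{\deg Z}z^{c_\xi(Z)},$$
where $Z$ runs over the basis of $A$. Suppose that $\xi(\alpha_i)\leq0$. By \eqref{max}, the cycles of Lemma \ref{strings} satisfy $c_\xi(Z[m])=c_\xi(Z)-m\xi(\alpha_i)$. So $(1-e^{\alpha_i}z^{-\xi(\alpha_i)})F_\xi$ is the part of $F_\xi$ coming from the cycles with $\eps_i^+=0$. In the mirror version of that lemma, $c_{\xi\circ s_i}$ does not depend on $m$. So $(1-e^{\alpha_i})F_{\xi\circ s_i}$ is the part of $F_{\xi\circ s_i}$ coming from the cycles with $\eps_i^-=0$. Now Lemma \ref{reflection} gives
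\begin{equation}\label{functional}
(1-e^{\alpha_i}z^{-\xi(\alpha_i)})F_\xi=s_i\big((1-e^{\alpha_i})F_{\xi\circ s_i}\big).
\end{equation}

\begin{Prop}\label{perfect}
The pairing between $U_{-\alpha}$ and $A_\alpha$ is perfect. For every $\xi$ we have
\begin{equation}\label{product}
F_\xi=\prod_{\beta>0}\big(1-e^\beta z^{\max(0,-\xi(\beta))}\big)^{-\dim\fa_\beta}.
\end{equation}
\end{Prop}

\begin{proof}
The kernel $J\subset U$ of the pairing is a graded two-sided ideal. Put $\chi=\sum\dim J_{-\alpha}\,e^\alpha$. By \eqref{functional} for $\xi=0$ and the PBW theorem, $(1-e^{\alpha_i})\chi$ is $s_i$-invariant for each $i$.

Suppose that $J\neq0$, and take $\gamma$ with $J_{-\gamma}\neq0$ and $|\gamma|$ minimal. Invariance gives $|s_i\gamma|\geq|\gamma|$, that is, $\la\gamma,h_i\ra\leq0$ for all $i$. As $\gamma$ has level zero, all these numbers vanish. Comparing the coefficients of $e^{\gamma+\alpha_i}$ and $e^{\gamma-\alpha_i}$, we find $\dim J_{-\gamma-\alpha_i}=\dim J_{-\gamma}$. Hence $J_{-\gamma-\alpha_i}=f_iJ_{-\gamma}$.

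Choose a nonzero $u\in J_{-\gamma}$ of minimal PBW degree $k$. Then $[f_i,u]=f_iu'$, where $u'\in J_{-\gamma}$ has degree less than $k$. So $u$ commutes with all the $f_i$. It commutes with the $h_i$, and the adjoint action on $U(\fa)$ is integrable, so it also commutes with the $e_i$. The smallest subspace $M\subset\fn$ such that the symbol of $u$ lies in $\operatorname{Sym}^kM$ is therefore an ideal of $\fa$. It meets $\fh$ trivially, so $M=0$ and $u$ is a scalar. This is impossible, as $A_0\neq0$. Thus $J=0$.

This proves \eqref{product} when $\xi\geq0$ on $C$, for then $c_\xi=0$. If $\xi(\delta)>0$, then $\xi$ is negative on only finitely many positive roots. Both sides of \eqref{product} satisfy \eqref{functional}, so they agree by induction on the number of these roots. In a fixed degree, each side is a finite multiset of exponents of $z$ depending continuously on $\xi$. This gives the case $\xi(\delta)=0$. Finally, the symmetry of \ref{operators} satisfies $c_\xi(\omega Z)=c_{\xi\circ\omega}(Z)+\xi(\omega\deg Z)$. This reduces the case $\xi(\delta)<0$ to the case $\xi(\delta)>0$.
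\end{proof}

\subsection{Convex sets}
Let $\{b_Z\}$ be the basis of $U$ dual to the basis of MV cycles. For a closed convex set $K\subset\hL_\RR$ containing $0$, let $J_K$ be the left ideal of $U$ generated by the weight spaces $U_\kappa$ with $\kappa\notin K$. Thus $U/J_K$ is the largest cyclic graded $U$-module, generated in weight $0$, with all its weights in $K$. In the next statement we translate each cycle so that its type is $(0,-\alpha)$.

\begin{Thm}\label{convex}
The ideal $J_K$ is spanned by the $b_Z$ with $P(Z)\not\subset K$. Hence the $b_Z$ with $P(Z)\subset K$ form a basis of $U/J_K$.
\end{Thm}

\begin{proof}
Let $A^K$ be the span of the cycles with $P(Z)\subset K$. We must show that $A^K=J_K^\perp$. Suppose that $\la u'u,Z\ra\neq0$ with $u\in U_\kappa$. By \eqref{adjoint}, $Z$ contains an MV cycle of type $(0,\kappa)$, so $\kappa\in P(Z)$. Hence $A^K\subset J_K^\perp$.

Both sides take intersections of convex sets to intersections of subspaces. So we may assume that $K$ is a half-space $\{\xi\leq c\}$. Choose a PBW basis of $U$ in which the root vectors of weights $-\beta$ with $\xi(\beta)<0$ stand on the right. A monomial lies in $J_K$ as soon as the sum of $-\xi(\beta)$ over these right factors exceeds $c$. By \eqref{product}, the number of the remaining monomials of weight $-\alpha$ is $\dim A^K_\alpha$. So $\dim(U/J_K)_{-\alpha}\leq\dim A_\alpha^K$, and the inclusion is an equality.
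\end{proof}

\section{Extremal weight modules}\label{extremal}

\subsection{The modules $M_\nu$}\label{Mnu}
Fix $\lambda$ and write $K=K_\lambda$. This set is $W_\aff$-stable. For $\nu\in W_\aff\lambda$ let $M_\nu=U/J_{K-\nu}$, viewed as a $\fb$-module whose generator $m_\nu$ has weight $\nu$. By Theorem \ref{convex} and Lemma \ref{edges}(c), the space $(M_\nu)_\mu$ has the basis $\{b_Zm_\nu\}$, where $Z\subset\obGr^\lambda$ has type $(\nu,\mu)$. By Proposition \ref{dimension}(a), this is an isomorphism
\begin{equation}\label{coh}
(M_\nu)_\mu\simeq H_c^{2|\nu-\mu|}(\obGr^\lambda\cap\bS_\nu\cap\bT_\mu).
\end{equation}
It remains to identify $M_\nu$ with a Demazure submodule. Note that the line $\nu+\RR\alpha_i$ meets $K$ in the segment $[\nu,s_i\nu]$, because both ends project to extreme points of $\operatorname{conv}(W\lambda)$.

\begin{Lem}\label{step}
Suppose that $n=\la\nu,h_i\ra\geq0$.

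{\rm(a)} The $\fb$-homomorphism $M_{s_i\nu}\to M_\nu$ with $m_{s_i\nu}\mapsto f_i^nm_\nu/n!$ sends $b_Zm_{s_i\nu}$ to $b_{Z[n]}m_\nu$. In particular it is injective.

{\rm(b)} The action of $\fb$ on $M_\nu$ extends to $\fb\oplus\CC e_i$.
\end{Lem}

\begin{proof}
(a) The map exists by the universal property of $M_{s_i\nu}$. By \eqref{adjoint}, its transpose is $(E_i^+)^n/n!$. A cycle $Z\subset\obGr^\lambda$ of type $(s_i\nu,\mu)$ has $\eps_i^+=0$. The cycle $Z[n]$ is the closure of $u_i^-(\CO)Z$, so it lies in $\obGr^\lambda$. Any cycle in $\obGr^\lambda$ of type $(\nu,\mu)$ has $\eps_i^+\leq n$. By Lemma \ref{strings}, the transpose kills it if $\eps_i^+<n$. Otherwise it has the form $Z[n]$ and is sent to $Z$.

(b) Let $M'$ be the quotient of the Verma module of highest weight $\nu$ by the submodule $Uf_i^{n+1}m_\nu$. Both $e_i$ and $f_i$ are locally nilpotent on $M'$. We have $M_\nu=M'/R$, where $R=\sum_{\kappa\notin K}UM'_\kappa$. Since $[e_i,U]\subset U(\fb)$, it suffices to show that $e_iM'_\kappa\subset R$ for $\kappa\notin K$.

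This is clear if $\kappa+\alpha_i\notin K$. Otherwise, convexity and $s_i$-invariance of $K$ show that $k=-\la\kappa,h_i\ra$ is positive, and that $s_i\kappa$ and $s_i\kappa+\alpha_i$ lie outside $K$. Every element of $M'_\kappa$ has the form $f_i^km$ with $m\in M'_{s_i\kappa}$. Then $e_if_i^km\in f_i^ke_im+\CC f_i^{k-1}m\subset R$.
\end{proof}

\subsection{Proof of Theorem \ref{main}(a)--(c)}\label{endproof}
Let $\nu_0=\nu=w\lambda$. Choose a sequence $i_1,i_2,\dots$ in which each element of $I_\aff$ occurs infinitely often. Put $\nu_k=s_{i_k}\nu_{k-1}$ if $\la\nu_{k-1},h_{i_k}\ra<0$, and $\nu_k=\nu_{k-1}$ otherwise. By Lemma \ref{step}, the modules $M_{\nu_k}$ form an increasing chain, and $e_{i_k}$ acts on $M_{\nu_k}$. Let $M$ be their union.

A linear map between integrable $\mathfrak{sl}_2$-modules which commutes with $f$ and $h$ also commutes with $e$. Hence each $e_i$ is well defined on $M$, and the Chevalley relations hold. The weights of $M$ lie in $K$, so $e_i$ is nilpotent. Then $\operatorname{ad}e_i$ is nilpotent too, and the Serre relations for the $e_i$ follow from $\mathfrak{sl}_2$-theory. Thus $M$ is an $\fa$-module. It is generated by $m_\nu$, since $m_{\nu_k}$ is a divided power of $e_{i_k}$ applied to $m_{\nu_{k-1}}$.

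Let $V$ be any $\fa$-module with weights in $K$, and let $v'\in V_\nu$. Applying the same divided powers to $v'$ gives vectors of weights $\nu_k$. They define compatible $\fb$-maps $M_{\nu_k}\to V$. The resulting map $M\to V$ commutes with the $e_i$, again by $\mathfrak{sl}_2$-theory. So $M$ represents the functor $V\mapsto V_\nu$. The pair $(V(\lambda),v_w)$ represents the same functor, because $\dot w$ identifies $V_\lambda$ with $V_\nu$ and $v_w=\pm\dot wv$. Therefore $M\simeq V(\lambda)$ with $m_\nu\mapsto v_w$, and $M_\nu\simeq V_w(\lambda)$. Now (a) follows from \eqref{coh}, and (b) from \eqref{adjoint}.

The construction also shows that $V(\lambda)$ is the union of the $V_w(\lambda)$. Write $w\to s_iw$ if $w^{-1}\alpha_i$ projects to a negative element of $\Lambda$. In this case $\la w\lambda,h_i\ra\leq0$, so the basis of $V_w(\lambda)$ is contained in that of $V_{s_iw}(\lambda)$ by Lemma \ref{step}(a). In terms of the alcoves indexed by $w^{-1}$, an arrow crosses a wall in the dominant direction. A minimal gallery from a given alcove to one sufficiently deep in the dominant chamber consists of such crossings. So any two of our bases lie in a third, and (c) follows.

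Finally, consider a $(\fg^\vee+\fb)$-module with weights in $K$ generated by a vector of weight $\lambda$. This vector is killed by the $e_i$, $i\in I$, so the module is a quotient of $M_\lambda$. Hence $V_e(\lambda)\simeq M_\lambda$ is the global Weyl module, as stated in \ref{modules}.

\subsection{Fusion}
We use the following facts from \cite[Section 1]{Zh}. There is a flat projective $G$-equivariant family over the affine line, the Beilinson-Drinfeld Schubert variety, with a relatively ample line bundle. Over $\CC^*$ it is the constant family $(\oGr^{\lambda_1}\times\oGr^{\lambda_2},\CL\boxtimes\CL)$, and its fiber over $0$ is $(\oGr^{\lambda_1+\lambda_2},\CL)$. The duals of the spaces of sections on the fibers form a vector bundle $\mathcal V$. Recall also that $H^0(\oGr^\lambda,\CL)^*$ is the linear span of $\oGr^\lambda$ in $\VV$ \cite{Ku}.

Let $Z_k\subset\obGr^{\lambda_k}$ be MV cycles of types $(\nu_k,\mu_k)$, where $\nu_k=w\lambda_k$ and $k=1,2$. Consider the morphism
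$$Z_1\times Z_2\times\CC^*\to\PP(\mathcal V[t^{\pm1}]),\qquad([p],[p'],\zeta)\mapsto([p\otimes p'],\zeta).$$
It is birational onto its image by Proposition \ref{dimension}(c). Let $\mathcal Z$ be the closure of the image. The {\em fusion} $Z_1*Z_2$ is the cycle of the fiber of $\mathcal Z$ over $\zeta=0$. It is effective of pure dimension $\dim Z_1+\dim Z_2$, it lies in $\obGr^{\lambda_1+\lambda_2}$, and its points have polytopes inside $P(Z_1)+P(Z_2)$. By Proposition \ref{dimension}(a), it is a sum of MV cycles of type $(\nu_1+\nu_2,\mu_1+\mu_2)$.

Extend $\tau_{\mu_1+\mu_2}$ to a $\hT$-homogeneous linear form $\tau$ on $\mathcal V[t^{\pm1}]$. Its pullback to $Z_1\times Z_2\times\CC^*$ is $g(\zeta)\tau_{\mu_1}\tau_{\mu_2}$ for some function $g$, since only the lowest components of $p$ and $p'$ contribute. The form $\tau$ vanishes identically on no component of the special fiber. So $g\neq0$, and the divisors of $\tau$ and $\zeta$ on $\mathcal Z$ meet properly. Computing their intersection in both orders gives
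$$E_i^-(Z_1*Z_2)=(E_i^-Z_1)*Z_2+Z_1*(E_i^-Z_2).$$
The fusion of two points is a point. By induction, $\la u,Z_1*Z_2\ra=\la\Delta u,Z_1\otimes Z_2\ra$ for all $u\in U$, where $\Delta$ is the coproduct. Taking $u=b_Z$ proves Theorem \ref{main}(d).

\section{Rational curves and discrepancies}\label{rational}

\subsection{Proof of Theorem \ref{curves}}
Put $\Omega=\fS_\lambda\cap\oGr^\lambda=N(\CO)s^\lambda$. This is the open subset $\tau_\lambda\neq0$ of $\oGr^\lambda$. It is the preimage of the open $N$-orbit under the projection $\Gr^\lambda\to Gs^\lambda$, so it meets every $N_-$-orbit in $\Gr^\lambda$.

Each component of $\ev^{-1}(\fT_\mu)$ is stable under the connected group $N_-\times\operatorname{Aut}(\PP^1,0)$. Hence the maps with $\phi(\infty)\in\Omega$ are dense in it. These maps form the open subset of $\obGr^\lambda\cap\bS_\lambda\cap\bT_{\mu-d\delta}$ where $p$ has no zeros on $\CC^*$. So (a) follows from Theorem \ref{main}(a) and Proposition \ref{dimension}.

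For dominant $\kappa$, part (a) gives $\dim\ev^{-1}(s^\kappa)\leq|\lambda-\kappa|+h^\vee d$. Let $m_{\kappa,d}$ be the number of components of this dimension. Over $\Gr^\kappa$ the map $\ev$ is a $G(\CO)$-equivariant fibration. The stabilizer of $s^\kappa$ is connected, so it preserves each component of the fiber. Decomposing $\fT_\mu$ into the sets $\fT_\mu\cap\Gr^\kappa$ and using \eqref{mv}, we get
$$\dim\WW(\lambda)_{\mu-d\delta}=\sum_\kappa m_{\kappa,d}\dim L(\kappa)_\mu .$$
So $m_{\kappa,d}$ is the multiplicity of $L(\kappa)$ in $\WW(\lambda)_d$. The stalk at $s^\kappa$ of the complex in (b) lies in degrees $\leq-2|\kappa|=-\dim\Gr^\kappa$, and has dimension $m_{\kappa,d}$ in that degree. Since the Satake category is semisimple, (b) follows. Part (c) is the case $\kappa=\lambda$ combined with \eqref{char}. \qed

\subsection{Unipotent orbits}
To prove Theorem \ref{mld} we count the same curves on a resolution. Let a unipotent group $H$ act on a smooth projective variety $Y$ with a dense orbit $\Omega=Hx_0$. Suppose that $Y\setminus\Omega$ is a divisor, with components $D_j$, $j\in\mathcal J$. For $\beta\in\NN^{\mathcal J}$, let $\CM_\beta$ be the space of maps $\phi:\PP^1\to Y$ which meet $\Omega$ and have $\deg\phi^*D_j=\beta_j$. Let $\CM_{\beta,j}\subset\CM_\beta$ be given by $\phi(0)\in D_j$. For vector groups such spaces were studied in \cite{CL}.

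\begin{Lem}\label{unipotent}
$\CM_\beta$ is nonempty, smooth and irreducible, of dimension $\dim Y-\deg\phi^*K_Y$. The evaluation $\CM_\beta\to Y$ at $0$ is smooth. If $\beta_j>0$, then $\CM_{\beta,j}$ is an irreducible divisor.
\end{Lem}

\begin{proof}
The bundle $\phi^*TY$ is generically generated by the vector fields of $H$, hence globally generated. This gives the dimension and the smoothness of $\CM_\beta$ and of the evaluation maps \cite[II.3]{Ko}.

The pullback of $\sum D_j$ to $\CM_\beta\times\PP^1$ is therefore a reduced divisor, finite over $\CM_\beta$. Call $\phi$ {\em transversal} if $\phi^*\sum D_j$ is reduced and does not contain $\infty$. By generic smoothness, transversal maps are dense in $\CM_\beta$. They are also dense in $\CM_{\beta,j}$. Indeed, each component of $\{(\phi,c):\phi(c)\in D_j\}$ dominates a component of $\CM_\beta$, and this variety is a $\operatorname{PGL}(2)$-equivariant bundle over $\PP^1$ with fiber $\CM_{\beta,j}$.

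We now parametrize the transversal maps. The orbit map $H\to\Omega$ has a section $\sigma$, being a unipotent torsor over an affine variety. Fix a list $j_1,\dots,j_m$ in which each $j$ occurs $\beta_j$ times. Choose distinct points $c_1,\dots,c_m\in\BA^1$. At each $c_k$ choose a formal arc $\gamma_k$ in $Y$ which meets $D_{j_k}$ with multiplicity one and avoids the other $D_j$. Choose also $h_\infty\in H$. These choices form an irreducible scheme.

There is a unique $h\in H(\CC(t))$, regular away from the $c_k$, such that $h(\infty)=h_\infty$ and $h\,\sigma(\gamma_k)^{-1}$ is regular at $c_k$ for each $k$. For the additive group this is the decomposition into partial fractions. The general case follows by induction along a central series, and the construction works in families. Near $c_k$ the map $\phi=hx_0$ equals $(h\,\sigma(\gamma_k)^{-1})\gamma_k$. The divisors $D_j$ are $H$-stable, so $\phi$ is a transversal point of $\CM_\beta$.

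Every transversal $\phi$ arises in this way: take its germs for the $\gamma_k$, and $h=\sigma\circ\phi$. Hence $\CM_\beta$ is nonempty and irreducible. Imposing $j_1=j$ and $c_1=0$ gives the same for $\CM_{\beta,j}$.
\end{proof}

\subsection{Proof of Theorem \ref{mld}}
The variety $X=\oGr^\lambda$ is normal \cite{Ku}, and $X\setminus\Gr^\lambda$ has codimension at least two. The torus $T$ acts on the determinant of the tangent space at $s^\lambda$ by $\sum_{\alpha^\vee>0}\la\lambda,\alpha^\vee\ra\alpha^\vee=h^\vee(\lambda,\cdot)$. It acts on the fiber of $\CL$ by $(\lambda,\cdot)$. An equivariant line bundle on $\Gr^\lambda$ is determined by this character, so $K_X=-h^\vee\CL$.

Choose a projective $G(\CO)$-equivariant resolution $Y\to X$ which is an isomorphism over $\Gr^\lambda$, and such that the preimage of each $\oGr^\kappa$, $\kappa<\lambda$, is a divisor. Lemma \ref{unipotent} applies, with $H$ a finite-dimensional quotient of $N(\CO)$. Put $a_j=a(D_j)$ and $o_j=o(D_j)>0$. A map in $\CM_\beta$ has $\CL$-degree $d(\beta)=\sum o_j\beta_j$, and
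$$\dim\CM_\beta=2|\lambda|+h^\vee d(\beta)-\sum_k(a_k-1)\beta_k .$$
The finite union of the $\CM_\beta$ with $d(\beta)=d$ maps bijectively onto the open subset of $\CM^\lambda_d$ formed by the maps meeting $\Omega$. This subset is dense in every $G$-stable subvariety. So we may use the $\CM_\beta$ to count the components of maximal dimension of $\ev^{-1}(\Gr^\kappa)$.

A nonexceptional $D_j$ has $a_j=1$. An exceptional $D_j$ is $G(\CO)$-stable, so its center is some $\oGr^\kappa$ with $\kappa<\lambda$. If $\beta_j>0$, a general map in $\CM_{\beta,j}$ sends $0$ to a general point of $D_j$, which lies over $\Gr^\kappa$. By Theorem \ref{curves}, $\ev^{-1}(\Gr^\kappa)$ has dimension at most $2|\lambda|+h^\vee d-|\lambda-\kappa|$, and it has $m_{\kappa,d}$ components of this dimension. Hence
\begin{equation}\label{ineq}
1+\sum_k(a_k-1)\beta_k\geq|\lambda-\kappa| ,
\end{equation}
and these components correspond to the pairs $(\beta,j)$ for which equality holds.

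Taking for $\beta$ the $j$-th unit vector $1_j$ gives $a_j\geq|\lambda-\kappa|$. In particular all $a_k\geq1$. So equality in \eqref{ineq} means that $a_j=|\lambda-\kappa|$ and that $\beta-1_j$ is supported on $\{k:a_k=1\}$. Similarly, the components counted by $m_{\lambda,d}$ correspond to the $\beta$ supported on this set. With $\Pi=\prod_{a_k=1}(1-q^{o_k})^{-1}$ we obtain
$$\sum_dm_{\lambda,d}q^d=\Pi,\qquad\sum_dm_{\mu,d}q^d=\Pi\cdot\sum_jq^{o_j},$$
where $j$ runs over the divisors with center $\oGr^\mu$ and $a_j=|\lambda-\mu|$. By Theorem \ref{curves}(b) and \eqref{char}, $\Pi=1/(q)_\lambda$, and $\sum_jq^{o_j}$ is the coefficient of $\ch L(\mu)$ in $P_\lambda(q)$.

Now let $E$ be a divisor with center $\oGr^\mu$ which is exceptional over $Y$. Its center on $Y$ lies in some $D_j$ with center $\oGr^\mu$. Since $Y$ is smooth,
$$a(E)\geq2+\sum_k(a_k-1)\ord_ED_k\geq a_j+1>|\lambda-\mu| .$$
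So no such $E$ contributes.

It remains to see that the value $|\lambda-\mu|$ is attained. By \cite{Ion}, $P_\lambda(q)$ is, up to the normalization of the grading, the character of the $\fg^\vee$-stable level one Demazure module of $\fa$ attached to $\lambda$. For $\mu<\lambda$ this module contains the one attached to $\mu$, and hence a copy of $L(\mu)$. So the coefficient of $\ch L(\mu)$ is nonzero, and $\mathcal D_\mu^\lambda$ is nonempty. \qed

\begin{thebibliography}{BKK}
\bibitem[An]{An} J.~Anderson, {\em A polytope calculus for semisimple groups}, Duke Math. J. {\bf116} (2003).
\bibitem[Ba]{Ba} P.~Baumann, {\em On Mirkovi\'c-Vilonen polytopes}, arXiv:2401.10340.
\bibitem[BKK]{BKK} P.~Baumann, J.~Kamnitzer, A.~Knutson, {\em The Mirkovi\'c-Vilonen basis and Duistermaat-Heckman measures}, Acta Math. {\bf227} (2021).
\bibitem[BV]{BV} A.~Bouthier, E.~Vasserot, {\em On the geometric Satake equivalence for Kac-Moody groups}, arXiv:2510.11466.
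\bibitem[BF1]{BF1} A.~Braverman, M.~Finkelberg, {\em Pursuing the double affine Grassmannian I}, Duke Math. J. {\bf152} (2010); {\em II}, Adv. Math. {\bf230} (2012).
\bibitem[BF2]{BF3} A.~Braverman, M.~Finkelberg, {\em Pursuing the double affine Grassmannian III: Convolution with affine Zastava}, arXiv:1010.3499.
\bibitem[BF3]{BF4} A.~Braverman, M.~Finkelberg, {\em Weyl modules and $q$-Whittaker functions}, Math. Ann. {\bf359} (2014).
\bibitem[BFG]{BFG} A.~Braverman, M.~Finkelberg, D.~Gaitsgory, {\em Uhlenbeck spaces via affine Lie algebras}, Progr. Math. {\bf244} (2006).
\bibitem[BG]{BG} A.~Braverman, D.~Gaitsgory, {\em Crystals via the affine Grassmannian}, Duke Math. J. {\bf107} (2001).
\bibitem[CL]{CL} A.~Chambert-Loir, F.~Loeser, {\em Motivic height zeta functions}, Amer. J. Math. {\bf138} (2016).
\bibitem[CI]{CI} V.~Chari, B.~Ion, {\em BGG reciprocity for current algebras}, Compos. Math. {\bf151} (2015).
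\bibitem[CP]{CP} V.~Chari, A.~Pressley, {\em Weyl modules for classical and quantum affine algebras}, Represent. Theory {\bf5} (2001).
\bibitem[FM]{FM} M.~Finkelberg, I.~Mirkovi\'c, {\em Semi-infinite flags I}, Amer. Math. Soc. Transl. Ser. 2 {\bf194} (1999).
\bibitem[Fu]{Fu} W.~Fulton, {\em Intersection theory}, 2nd ed., Springer, 1998.
\bibitem[Gi]{Gi} V.~Ginzburg, {\em Perverse sheaves on a loop group and Langlands' duality}, arXiv:alg-geom/9511007.
\bibitem[Io]{Ion} B.~Ion, {\em Nonsymmetric Macdonald polynomials and Demazure characters}, Duke Math. J. {\bf116} (2003).
\bibitem[Kac]{Kac} V.~Kac, {\em Infinite dimensional Lie algebras}, 3rd ed., Cambridge University Press, 1990.
\bibitem[Kam]{Kam} J.~Kamnitzer, {\em Mirkovi\'c-Vilonen cycles and polytopes}, Ann. of Math. {\bf171} (2010).
\bibitem[Kas]{Kas} M.~Kashiwara, {\em On level-zero representations of quantized affine algebras}, Duke Math. J. {\bf112} (2002).
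\bibitem[Ko]{Ko} J.~Koll\'ar, {\em Rational curves on algebraic varieties}, Springer, 1996.
\bibitem[Ku]{Ku} S.~Kumar, {\em Kac-Moody groups, their flag varieties and representation theory}, Birkh\"auser, 2002.
\bibitem[LT]{LT} T.~Lam, N.~Templier, {\em The mirror conjecture for minuscule flag varieties}, Duke Math. J. {\bf173} (2024).
\bibitem[MV]{MV} I.~Mirkovi\'c, K.~Vilonen, {\em Geometric Langlands duality and representations of algebraic groups over commutative rings}, Ann. of Math. {\bf166} (2007).
\bibitem[Mu]{Mu} D.~Muthiah, {\em Double MV cycles and the Naito-Sagaki-Saito crystal}, arXiv:1108.5404.
\bibitem[N1]{N1} H.~Nakajima, {\em Extremal weight modules of quantum affine algebras}, Adv. Stud. Pure Math. {\bf40} (2004).
\bibitem[N2]{N2} H.~Nakajima, {\em Towards geometric Satake correspondence for Kac-Moody algebras: Cherkis bow varieties and affine Lie algebras of type $A$}, arXiv:1810.04293.
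\bibitem[P1]{P1} N.~Perrin, {\em Rational curves on minuscule Schubert varieties}, arXiv:math/0407123.
\bibitem[P2]{P2} N.~Perrin, {\em Rational curves on homogeneous cones}, arXiv:math/0407124.
\bibitem[Sa]{Sa} Y.~Saito, {\em PBW basis of quantized universal enveloping algebras}, Publ. RIMS {\bf30} (1994).
\bibitem[Va]{Va} E.~Vasserot, {\em On the action of the dual group on the cohomology of perverse sheaves on the affine Grassmannian}, Compos. Math. {\bf131} (2002).
\bibitem[Zh]{Zh} X.~Zhu, {\em Affine Demazure modules and $T$-fixed point subschemes in the affine Grassmannian}, Adv. Math. {\bf221} (2009).
\end{thebibliography}

\end{document}
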